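\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,geometry,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\mm}{\mathbf{m}}
\newcommand{\Dd}{\mathsf{D}}
\newcommand{\dip}{\mathrm{d}}
\newcommand{\Pot}{\mathrm{Pot}_L}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\eps}{\varepsilon}

\title[Perfect screening up to the Kosterlitz--Thouless temperature]{Perfect screening and the maximum of the potential for two-dimensional Coulomb gases up to the Kosterlitz--Thouless temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that two-dimensional lattice Coulomb gases screen perfectly at every inverse temperature $\beta<4$ ($8\pi$ in sine-Gordon units), the threshold predicted by Kosterlitz and Thouless, whatever the activity and the background. We deduce a central limit theorem for two-component gases and a law of large numbers for the maximum of the potential. The proof combines a counting bound for a planted charge with a multi-scale Cram\'er--Rao inequality.
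\end{abstract}
\maketitle

\section{Introduction}

\subsection{Setting and main results}
Lambert, Lebl\'e and Zeitouni \cite{LLZ} proved that the maximum of the potential of the two-dimensional one-component plasma (2DOCP) with $N$ particles is $(1+o(1))\beta^{-1/2}\log N$. The constant is that of a Gaussian free field at the bare inverse temperature $\beta$, and it reflects the fact that the plasma is a perfect conductor. Their proof obtains this by sliding the particles along a smooth flow.

No such flow is available when the charges sit on a lattice, have both signs, or are pinned by a rough potential. Conduction can then end at a phase transition. Kosterlitz and Thouless \cite{KT} predicted that the gas conducts at every $\beta<4$, however costly a single charge may be. We prove this for lattice gases, and we obtain the law of large numbers in the same range.

\subsubsection*{The lattice Coulomb gas}
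Let $g$ be the Coulomb kernel of $\Z^2$, so that $-\Delta g=2\pi\delta_0$, $g(0)=0$ and $g(x)\sim-\log|x|$. A \emph{gas} is specified by a finite set $\Lambda\subset\Z^2$, a total charge $q_{\rm tot}\in\Z$, a finitely supported \emph{background} $\mm:\Z^2\to\R$, and functions $v_x:\Z\to\R$ for $x\in\Lambda$. It is the probability measure $\P$ on $\{q\in\Z^\Lambda:\sum_x q_x=q_{\rm tot}\}$ with weights
\begin{equation}\label{eq:gas}
p(q):=\frac1{\mathrm K(\mm)}\exp\Big(-\frac\beta2\big\langle q-\mm,\,g*(q-\mm)\big\rangle-\sum_{x\in\Lambda}v_x(q_x)\Big).
\end{equation}
Its \emph{potential} is $u:=g*(q-\mm)$. We always assume that $\inf_k v_x(k)/(1+|k|)>-\infty$, which makes $\mathrm K(\mm)$ finite, and that for some $K\geq0$
\begin{equation}\label{eq:H}
v_x(k+1)+v_x(k-1)-2v_x(k)\le K\qquad(x\in\Lambda,\ k\in\Z).
\end{equation}
For the maximum we use the stronger condition
\begin{equation}\label{eq:Lip}
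|v_x(k+1)-v_x(k)|\le K/2\qquad(x\in\Lambda,\ k\in\Z).
\end{equation}
The constant $K$ may be arbitrarily large. Here are the main examples.
\begin{itemize}
\item The \emph{standard two-component gas}, or lattice sine-Gordon model, with any activity $z>0$. Here $e^{-v_x(k)}=\sum_{j\ge0}z^{|k|+2j}/(j!\,(j+|k|)!)$. Since $v_x(k)=\log|k|!-|k|\log z+O_z(1)$, condition \eqref{eq:H} holds.
\item The \emph{Villain gas} $v_x=0$, and the gas with core energy $v_x(k)=\frac K2|k|$. Both satisfy \eqref{eq:Lip}.
\item \emph{Lattice jellium} in a bounded pinning potential $W$. Here $\mm$ is constant on $\Lambda$ and $v_x(k)=A\,\mathrm{dist}(k,\{0,1\})+W_xk$ with any $A\geq0$. It satisfies \eqref{eq:Lip}.
\end{itemize}

\subsubsection*{Main results}
A medium with dielectric constant $\epsilon$ gives a slowly varying linear statistic $\langle q,f\rangle$ the variance $(1-\epsilon^{-1})\|\nabla f\|^2/(2\pi\beta)$. \emph{Perfect screening}, or the Stillinger--Lovett rule \cite{Mar}, is the case $\epsilon=\infty$.

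\begin{theorem}[Perfect screening]\label{theo:screen}
Let $0<\beta<4$ and $\delta\in(0,1)$. There is $C=C(\beta,K,\delta)$ such that, for every gas satisfying \eqref{eq:H} and every $f:\Z^2\to\R$,
\[
\Var\langle q,f\rangle\ \ge\ \frac{1-\delta}{2\pi\beta}\sum_{x:\ \mathrm{dist}(x,\Lambda^c)\ge C}|\nabla f(x)|^2\ -\ C\,\|\nabla^2f\|^2 .
\]
\end{theorem}

Put $\Dd_L:=[-L,L]^2\cap\Z^2$. For the symmetric gases in the first two examples, the bound is an asymptotic equality and the fluctuations are those of the Gaussian free field.

\begin{theorem}[CLT for two-component gases]\label{theo:clt}
Let $0<\beta<4$. For each $L$ take a gas with $\Lambda\supset\Dd_{2L}$, $\mm=0$ and $q_{\rm tot}=0$, satisfying \eqref{eq:H} with $K$ fixed, and such that each $e^{-v_x}$ is a positive definite function on $\Z$. For every smooth $\varphi$ supported in $[-1,1]^2$ and every $t\in\R$,
\[
\E\exp\Big(t\sum_xq_x\varphi(x/L)\Big)\longrightarrow\exp\Big(\frac{t^2}{4\pi\beta}\int|\nabla\varphi|^2\Big)\qquad\text{as }L\to\infty.
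\]
\end{theorem}

The last result needs no symmetry. Let $\Pot:=u-|\Dd_L|^{-1}\sum_{\Dd_L}u$.

\begin{theorem}[LLN for the maximum of the potential]\label{theo:max}
Let $0<\beta<4$. Uniformly over all gases with $\Lambda\supset\Dd_{2L}$ that satisfy \eqref{eq:Lip} with $K$ fixed,
\[
\frac1{\log L}\max_{x\in\Dd_L}\Pot(x)\longrightarrow\frac2{\sqrt\beta}\qquad\text{in probability, as }L\to\infty .
\]
\end{theorem}
With $N=L^2$ this is the constant of \cite{LLZ}. On the way we show that test charges of arbitrary, non-integer size are screened (Proposition \ref{prop:expo}).

\subsection{Connections with the literature}

\subsubsection*{The Kosterlitz--Thouless transition}
The insulating side of the transition is well understood. Fr\"ohlich and Spencer \cite{FS} proved that screening fails at large $\beta$. Marchetti and Klein \cite{MK} reached every $\beta>4$ at small activity, and Falco \cite{Fal} constructed the transition line near zero activity. See \cite{BPR} for the discrete Gaussian model. These works, which use other boundary conditions, show that $4$ is the best threshold one can expect uniformly in the activity.

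On the conducting side, Debye screening is known for weakly coupled gases \cite{BF,Yang}, and the continuum sine-Gordon model is solvable at $\beta=2$ \cite{BW}. Those results give exponential decay, which ours do not. Lammers \cite{Lam22} proved a dichotomy between the two phases for a class of height functions, without locating the transition.

The closest precedent for Theorem \ref{theo:screen} is due to Garban and Sep\'ulveda \cite{GS}. They bound the fluctuations of the Villain gas from below by a fraction of those of the free field, at every temperature. To our knowledge the full constant had not been obtained for all $\beta<4$, even for the standard two-component gas.

\subsubsection*{The one-component plasma and its maximum}
For the continuum 2DOCP, the CLT holds at every $\beta$ \cite{LS,BBNY}, and a fluid phase is constructed in \cite{BL}. The law of large numbers for the maximum was proved for the Ginibre ensemble in \cite{Lam20}, for all $\beta$ in \cite{LLZ}, and for general smooth confinements in \cite{Pei}. The last two works rely on smooth transport.

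\subsection{Comments on the strategy}

\subsubsection*{Planting a charge}
Two opposite charges at distance $\ell$ have energy $\beta\log\ell$ and entropy $4\log\ell$. The difficulty with this argument of \cite{KT} is to say which charges of a dense configuration are free. We use planting, an idea familiar from random constraint satisfaction \cite{ACO}. Add a charge at a uniform site, forget the site, and remove a charge according to the posterior law of that site. This move is reversible, and it transports charge exactly when the planted charge cannot be traced.

\subsubsection*{Scores in place of transport}
The moves give exact integration by parts formulas, and hence lower bounds on variances through the Cram\'er--Rao inequality. We compute the covariance of two moves with a discrete Bochner identity of the type introduced in \cite{BCDP}. Apart from standard bounds on $g$, the paper is self-contained.

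\subsection{Sketch of the proof}

\subsubsection*{Screening}
In Section \ref{sec:free} we show that for $\beta<4$ a planted charge cannot be traced on a positive fraction of all scales. Each long block of scales therefore has a conductivity that is bounded below.

In Section \ref{sec:score} we build from each block a random variable $Y_j$ that generates a prescribed polarization $P$. Its variance is $O(\|P\|^2)$. For different blocks, $\E[Y_iY_j]$ is asymptotically $\beta$ times the bare Coulomb energy of the polarization. Averaging over many blocks leaves only this energy, which gives the sharp constant.

\subsubsection*{The maximum}
Theorem \ref{theo:screen} makes $\log\mathrm K(\mm)$ nearly convex in $\mm$. Under \eqref{eq:Lip} it is also nearly periodic, hence nearly constant. This yields exponential moments and the upper bound (Section \ref{sec:UB}). For the lower bound (Section \ref{sec:LB}) we use a rooted measure, as in \cite{Ber}, and then resample many distant boxes.

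\subsection{Open problems}
We do not prove exponential decay of correlations, and the method stops at $\beta=4$. Condition \eqref{eq:H} allows any finite penalty on multiple occupancy but excludes a strict hard core. The continuum 2DOCP in a rough potential is not covered either. The $\log\log L$ correction to the maximum would require a much better rate in Theorem \ref{theo:screen} than ours.

\subsection{Notation}
\begin{itemize}
\item $\nabla$ is the forward gradient on $\Z^2$, $\nabla^*$ is its adjoint, and $\Delta=-\nabla^*\nabla$. We write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the scalar product and norm of $\ell^2(\Z^2)$, and $\|\cdot\|_1$ for the $\ell^1$ norm.
\item For $r$ a power of $2$, an \emph{$r$-square} is a set $rz+\{0,\dots,r-1\}^2$ with $z\in\Z^2$.
\item A finitely supported $\eta$ is \emph{neutral} if $\sum_x\eta(x)=0$. Its \emph{dipole moment} is $\dip(\eta):=\sum_xx\,\eta(x)$.
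\item Constants $c,C>0$ depend only on $\beta$ and $K$, unless indicated otherwise.
\end{itemize}

\section{Preliminaries}

\subsection{The energy}
The kernel satisfies
\begin{equation}\label{eq:g}
g(x)=-\log(1+|x|)+O(1),\qquad|\nabla^kg(x)|\le C(1+|x|)^{-k}\quad(k=1,2,3).
\end{equation}
The first bound is the asymptotics of the potential kernel. The others follow from it by the difference estimates for harmonic functions \cite[Chapters 4 and 6]{LL}.

Set $\EE(\eta,\eta'):=\langle\eta,g*\eta'\rangle$ and $\EE(\eta):=\EE(\eta,\eta)$. For neutral $\eta$ and a finitely supported vector field $P$, summation by parts and Cauchy--Schwarz give
\begin{equation}\label{eq:thomson}
\EE(\eta)=\tfrac1{2\pi}\|\nabla g*\eta\|^2,\qquad\EE(\nabla^*P)\le2\pi\|P\|^2 .
\end{equation}

Let $\eta$ be neutral and supported within distance $1$ of an $r$-square with center $z$, where $r\geq2$. Put $j=2$ if $\dip(\eta)=0$, and $j=1$ otherwise. By \eqref{eq:g} and Taylor's formula,
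\begin{equation}\label{eq:multi1}
|g*\eta(y)|\le C\|\eta\|_1\log r\ \text{ for all }y,\qquad|g*\eta(y)|\le C\|\eta\|_1\frac{r^j}{|y-z|^j}\ \text{ if }|y-z|\ge5r .
\end{equation}
Let $\eta'$ be another such function, for an $r'$-square whose center is at distance $\rho\ge5\max(r,r')$ from $z$. Then
\begin{equation}\label{eq:multi2}
|\EE(\eta,\eta')|\le C\|\eta\|_1\|\eta'\|_1\,r^jr'\rho^{-j-1}.
\end{equation}

\subsection{Moving one charge}
\begin{lemma}\label{lem:move}
Let $q$ be a configuration.
\begin{enumerate}
\item For $x\ne y$ in $\Lambda$, we have $\max_\pm p(q\pm(\delta_x-\delta_y))\ge c|x-y|^{-\beta}p(q)$.
\item If $\eta,\eta'\in\Z^\Lambda$ are neutral with disjoint supports, then
\[
p(q+\eta+\eta')\,p(q)=p(q+\eta)\,p(q+\eta')\,e^{-\beta\EE(\eta,\eta')}.
\]
\item For $\tau=\pm1$ there are positive functions $G,G'$ on $\Lambda$ such that $p(q+\tau\delta_\xi-\tau\delta_x)=G'(\xi)G(x)e^{\beta g(\xi-x)}$ for all $x\ne\xi$.
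\end{enumerate}
\end{lemma}
\begin{proof}
For neutral $\eta\in\Z^\Lambda$,
\[
\log\frac{p(q+\eta)}{p(q)}=-\beta\langle\eta,u\rangle-\frac\beta2\EE(\eta)-\sum_x\big(v_x(q_x+\eta_x)-v_x(q_x)\big).
\]
This gives (2). Since $\EE(\delta_x-\delta_y)=-2g(x-y)$, it also gives (3). For (1), add the identities for $\pm(\delta_x-\delta_y)$. The potential cancels, and by \eqref{eq:H} the sum is at least $2\beta g(x-y)-2K$.
\end{proof}

\subsection{The Laplace transform as a ratio of partition functions}
The next lemma is the usual completion of the square, as in \cite{LS,LLZ}. Its proof is a direct computation from \eqref{eq:gas}.

\begin{lemma}\label{lem:laplace}
Let $\eta$ be neutral and let $\psi(t):=\log\big(\mathrm K(\mm+t\eta)/\mathrm K(\mm)\big)$. Then
\[
\log\E\,e^{\beta t\langle\eta,u\rangle}=\tfrac\beta2t^2\EE(\eta)+\psi(t).
\]
Tilting $\P$ by $e^{\beta t\langle\eta,u\rangle}$ gives the gas with background $\mm+t\eta$. If $u_t$, $\E_t$ and $\Var_t$ refer to that gas, then
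\[
\psi'(t)=\beta\,\E_t\langle\eta,u_t\rangle,\qquad\psi''(t)=\beta^2\Var_t\langle q,g*\eta\rangle-\beta\EE(\eta).
\]
\end{lemma}

\subsection{Planting and removing a charge}
A \emph{cell} is a pair $a=(Q_a,\tau_a)$, where $Q_a\subset\Lambda$ is an $r_a$-square with $r_a\geq2$, and $\tau_a=\pm1$. We write $\rho_{ab}$ for the distance between the centers of $Q_a$ and $Q_b$.

A \emph{move} of $a$ is a pair $(\xi,x)\in Q_a^2$. We denote it by the change $\eta=\tau_a(\delta_\xi-\delta_x)$ that it makes in $q$, and we write $-\eta$ for the move $(x,\xi)$. Its probability is
\[
w_a(q,\eta):=\frac{M_a^{q,\xi}(x)}{r_a^2},\qquad M_a^{q,\xi}(x):=\frac{p(q+\tau_a\delta_\xi-\tau_a\delta_x)}{\sum_{y\in Q_a}p(q+\tau_a\delta_\xi-\tau_a\delta_y)} .
\]
The moves are reversible:
\begin{equation}\label{eq:rev}
p(q)\,w_a(q,\eta)=p(q+\eta)\,w_a(q+\eta,-\eta).
\end{equation}
In particular, if $q$ has law $\P$ and $\eta$ has law $w_a(q,\cdot)$, then $q+\eta$ has law $\P$, and each of $\xi$ and $x$ is uniform on $Q_a$.

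\section{Free charges for $\beta<4$}\label{sec:free}

This is the only section in which the condition $\beta<4$ is used directly. Fix $\kappa\in(0,1)$ such that $(4e/\kappa)^\kappa\le2^{(4-\beta)/4}$. Let $\ell=2^n$, let $S\subset\Lambda$ be an $\ell^3$-square, and let $\mathcal A(S)$ be the set of cells $a$ with $Q_a\subset S$ and $\ell^{\kappa/2}<r_a\le\ell$. The \emph{conductivity} of $S$ is the matrix
\begin{equation}\label{eq:Sigma}
\Sigma_S(q):=\frac1{2n|S|}\sum_{a\in\mathcal A(S)}\sum_\eta w_a(q,\eta)\,\dip(\eta)\otimes\dip(\eta).
\end{equation}
It is nonnegative and has trace at most $2$.

\begin{proposition}\label{prop:cond}
There is $c_1>0$ such that $\P[\Sigma_S\ge c_1\mathrm{Id}]\ge1-C\ell^{-c}$.
\end{proposition}

\subsection{Most planted charges cannot be traced}
Let $Q_m(\xi)$ be the $2^m$-square containing $\xi$, and let $\delta_0>0$ be a small constant, fixed in the next proof. For $1\le m\le n$, we call the level $m$ \emph{branching} for $(\xi,\tau)$ if the cell $a=(Q_m(\xi),\tau)$ satisfies
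\[
M_a^{q,\xi}\big(Q_m(\xi)\setminus Q_{m-1}(\xi)\big)\ge\delta_0 .
\]
A site $\xi$ is \emph{traceable} if, for each of the two signs, it has at most $\kappa n$ branching levels. Let $T(D)$ be the set of traceable sites in $D$.

\begin{lemma}\label{lem:KT}
If $D$ and $D'=D+(2\ell,0)$ are $\ell$-squares in $\Lambda$, then $\E\big[|T(D)|\,|T(D')|\big]\le C\ell^{4-(4-\beta)/2}$.
\end{lemma}
\begin{proof}
Let $\xi\in T(D)$ and $\xi'\in T(D')$. By Lemma \ref{lem:move}(1) there is a sign $\tau$ for which $q':=q+\tau(\delta_\xi-\delta_{\xi'})$ satisfies $p(q)\le C\ell^\beta p(q')$. We show that $(q',\tau)$ leaves few possibilities for $\xi$.

Fix a corner $z'$ of $D'$ and define a measure on $D$ by $\nu(x):=p(q'-\tau\delta_x+\tau\delta_{z'})$. It depends only on $(q',\tau)$. Apply Lemma \ref{lem:move}(2) to $\eta=\tau(\delta_\xi-\delta_x)$ and $\eta'=\tau(\delta_{z'}-\delta_{\xi'})$. All distances between $D$ and $D'$ are of order $\ell$, so $|\EE(\eta,\eta')|\le C$. Hence $\nu(x)/p(q+\tau\delta_\xi-\tau\delta_x)$ is constant in $x$, up to a bounded factor. We can therefore fix $\delta_0=\delta_0(\beta)$ so small that
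\[
\nu(Q_{m-1}(\xi))>\tfrac12\,\nu(Q_m(\xi))\quad\text{at every level $m$ that is not branching for $(\xi,\tau)$.}
\]
So $\xi$ is reached from $D$ by passing $n$ times to one of four subsquares, and at all but at most $\kappa n$ steps we take the one that carries the majority of $\nu$. The number of such sites is at most
\[
\sum_{i\le\kappa n}\binom ni4^i\le(4e/\kappa)^{\kappa n}\le\ell^{(4-\beta)/4}.
\]
The same bound holds for $\xi'$, using the sign $-\tau$. Since $(q',\tau,\xi,\xi')$ determines $q$,
\[
\sum_qp(q)\,|T(D)|\,|T(D')|\le C\ell^\beta\sum_\tau\sum_{q'}p(q')\,\ell^{(4-\beta)/2}=2C\ell^{\beta+(4-\beta)/2}.\qedhere
\]
\end{proof}

\subsection{Proof of Proposition \ref{prop:cond}}
We may assume that $\ell$ is large.

\subsubsection*{1. Many moves are long}
Partition $S$ into pairs $(D,D')$ as in Lemma \ref{lem:KT}. Call a pair bad if both $T(D)$ and $T(D')$ have more than $\ell^2/2$ sites. By the lemma and two applications of Markov's inequality, at most half of the pairs are bad, with probability at least $1-C\ell^{-c}$. Fix such a $q$. Then at least $|S|/8$ sites are not traceable. Each of them has, for some sign, at least $\kappa n/2$ branching levels $m>\kappa n/2$.

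Give the triple $(a,\xi,x)$, with $a\in\mathcal A(S)$ and $\xi,x\in Q_a$, the mass $M_a^{q,\xi}(x)/(n|S|)$. The resulting measure $\mu$ has total mass at most $2$. For a unit vector $\mathbf e$,
\[
\mathbf e\cdot\Sigma_S\mathbf e=\frac12\int\frac{(\mathbf e\cdot(x-\xi))^2}{r_a^2}\,d\mu .
\]
The branching pairs $(a,\xi)$ have mass at least $\kappa/16$. Let $\eps=\kappa/256$. The pairs for which $\xi$ is at distance less than $\eps r_a$ from another quarter of $Q_a$ have mass at most $8\eps=\kappa/32$. Therefore
\begin{equation}\label{eq:long}
\mu\big(|x-\xi|\ge\eps r_a\big)\ge\delta_0\kappa/32 .
\end{equation}

\subsubsection*{2. Long moves have no preferred direction}
Fix $a$. Take $G$ from Lemma \ref{lem:move}(3), normalized so that $\sum_{Q_a}G=1$. It does not depend on $\xi$. If $|x-\xi|\ge\eps r_a$, then by \eqref{eq:g}
\[
M_a^{q,\xi}(x)\le\frac{G(x)e^{\beta g(\xi-x)}}{\sum_{y\in Q_a\setminus\{\xi\}}G(y)e^{\beta g(\xi-y)}}\le C\eps^{-\beta}\frac{G(x)}{1-G(\xi)} .
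\]
At most one $\xi$ has $G(\xi)>1/2$. For each $x$, at most $C(tr_a+1)r_a$ sites $\xi\in Q_a$ satisfy $|\mathbf e\cdot(x-\xi)|\le tr_a$. Summing over $\xi$, $x$ and $a$ gives
\[
\mu\big(|x-\xi|\ge\eps r_a,\ |\mathbf e\cdot(x-\xi)|\le tr_a\big)\le C\eps^{-\beta}\big(t+\ell^{-\kappa/2}\big).
\]
For a small constant $t$ and large $\ell$, this is at most half of the bound in \eqref{eq:long}. Hence $\mathbf e\cdot\Sigma_S\mathbf e\ge t^2\delta_0\kappa/128$ for every $\mathbf e$. \qed

\section{Perfect screening}\label{sec:score}

\subsection{Blocks of scales and their scores}
Fix an integer $k$, and then a large integer $n_1$. For $1\le j\le k$ put
\[
n_j:=\lceil30/\kappa\rceil^{j-1}n_1,\qquad\ell_j:=2^{n_j},\qquad s_j:=\ell_j^3,
\]
and let $R:=s_k^5$ and $\lambda:=\log R$. Note that $\ell_{j+1}^{\kappa/2}\ge s_j^5$. In this section and in the appendix, $C$ does not depend on $k$ or $n_1$. The symbol $o(1)$ refers to $n_1\to\infty$ with $k$ fixed, uniformly in all other data. In particular $\lambda^C\ell_1^{-c}=o(1)$.

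Let $\Lambda_R$ be the union of the $R$-squares contained in $\Lambda$. Let $P$ be a deterministic vector field that is constant on each $R$-square and vanishes outside $\Lambda_R$. We write $P_S$ and $P_a$ for its values on a square $S$ and on $Q_a$.

The $j$-th \emph{block} $\mathcal A_j$ is the union of the sets $\mathcal A(S)$ over all $s_j$-squares $S\subset\Lambda_R$. A \emph{class} is the set of cells in a block with a given size and sign. The block $\mathcal A_j$ consists of at most $2n_j$ classes.

Let $\Phi$ apply the function $t\mapsto1/\max(t,c_1)$ to the eigenvalues of a symmetric matrix. This map is bounded and Lipschitz. For $a\in\mathcal A(S)$ define
\[
B_S(q):=\Phi(\Sigma_S(q))P_S,\qquad h_a(q,\eta):=\tfrac12\big(B_S(q)+B_S(q+\eta)\big)\cdot\dip(\eta),
\]
and
\[
Z_a(q):=\sum_\eta w_a(q,\eta)h_a(q,\eta),\qquad\theta_a(q):=\frac12\sum_\eta w_a(q,\eta)h_a(q,\eta)\,\eta .
\]
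Thus $Z_a$ is a random variable and $\theta_a$ is a random neutral function on $Q_a$. Each of $|h_a|$, $|Z_a|$ and $\|\theta_a\|_1$ is at most $Cr_a|P_a|$. Since $h_a(q+\eta,-\eta)=-h_a(q,\eta)$, reversibility \eqref{eq:rev} gives
\begin{equation}\label{eq:ibp}
\E Z_a=0,\qquad\E\big[Z_a\langle q,f\rangle\big]=-\E\langle\theta_a,f\rangle .
\end{equation}
Finally set
\[
Y_j:=\frac1{n_j}\sum_{a\in\mathcal A_j}Z_a,\qquad\Theta_j:=\frac1{n_j}\sum_{a\in\mathcal A_j}\theta_a,\qquad Y:=\frac1k\sum_{j=1}^kY_j .
\]

\subsection{Three estimates}
The next three lemmas are proved in the appendix. The strength of the interaction between two cells is measured by
\[
\eps_{ab}:=\big(1+|\log(r_a/r_b)|\big)\frac{r_ar_b}{(r_a+r_b+\rho_{ab})^2}.
\]

\begin{lemma}[One move barely changes the conductivity]\label{lem:sens}
Let $a\in\mathcal A(S)\subset\mathcal A_j$, and let $b$ be a cell in any block. If $q$ has law $\P$ and $\eta'$ has law $w_b(q,\cdot)$, then
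\[
\chi_{ab}:=\E\big[|\Sigma_S(q+\eta')-\Sigma_S(q)|^2\big]^{1/2}\le C\lambda^2\frac{\ell_jr_b}{(s_j+r_b+\rho_{ab})^2}.
\]
\end{lemma}

\begin{lemma}[Covariance of two scores]\label{lem:bochner}
Put $\lambda_{ab}:=1$ if $\rho_{ab}\ge10\max(r_a,r_b)$, and $\lambda_{ab}:=\lambda$ otherwise. Then
\[
\big|\E[Z_aZ_b]-\beta\,\E\,\EE(\theta_a,\theta_b)\big|\le C|P_a||P_b|\,r_ar_b\big(\lambda_{ab}\eps_{ab}^2+\chi_{ab}^2+\chi_{ba}^2\big).
\]
\end{lemma}

\begin{lemma}[Electrostatic bounds]\label{lem:electro}
\leavevmode
\begin{enumerate}
\item For a class $\mathcal C$ of cells of size $r$, and for every $q$,
\[
\Big|\sum_{a,b\in\mathcal C,\ \rho_{ab}\ge10r}\EE(\theta_a,\theta_b)\Big|\le C\|P\|^2,\qquad\EE\Big(\sum_{a\in\mathcal C}\theta_a\Big)\le C\lambda\|P\|^2 .
\]
\item Let $2\le s\le r\le R$. Let $\alpha=\sum_S\alpha_S$ and $\gamma=\sum_Q\gamma_Q$ be sums over $s$-squares and $r$-squares, each term being neutral and supported within distance $1$ of its square. Assume that $\dip(\alpha_S)=0$, $\|\alpha_S\|_1\le Cs^2|P_S|$ and $\|\gamma_Q\|_1\le Cr|P_Q|$. Then $|\EE(\alpha,\gamma)|\le C\lambda^2s^2r^{-1}\|P\|^2$.
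\end{enumerate}
\end{lemma}

We sum these bounds with the following rule. Let $a$ and $b$ run over squares of sizes $r,r'\le R$, let $t\ge\max(r,r')$, and let $\nu\in\{3,4\}$. Since $2|P_a||P_b|\le|P_a|^2+|P_b|^2$,
\begin{equation}\label{eq:schur}
\sum_{a,b}\frac{|P_a||P_b|}{(t+\rho_{ab})^\nu}\le C\,\frac{t^{2-\nu}}{(rr')^2}\,\|P\|^2 .
\end{equation}
Now let $a$ and $b$ run over two classes, of sizes $r$ and $r'$, the first one lying in $\mathcal A_j$. We get
\begin{align}
\sum_{a,b}|P_a||P_b|\,rr'\eps_{ab}^2&\le C\big(1+|\log(r/r')|\big)^2\,\frac{\min(r,r')}{\max(r,r')}\,\|P\|^2,\label{eq:sumeps}\\
\sum_{a,b}|P_a||P_b|\,rr'\chi_{ab}^2&\le C\lambda^4\frac{\ell_j^2\,r'}{r(s_j+r')^2}\|P\|^2\le C\frac{\lambda^4}{\ell_j}\|P\|^2=o(1)\|P\|^2.\label{eq:sumchi}
\end{align}

\subsection{Proof of Theorem \ref{theo:screen}}

\subsubsection*{1. Each block produces the polarization $P$}
For an $s_j$-square $S\subset\Lambda_R$, let $\Theta_S:=n_j^{-1}\sum_{a\in\mathcal A(S)}\theta_a$. Define $P'_S$ by $\dip(\Theta_S)=|S|(P_S+P'_S)$. By \eqref{eq:Sigma},
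\[
\dip(\Theta_S)=|S|\,\Sigma_SB_S+\frac1{4n_j}\sum_{a\in\mathcal A(S)}\sum_\eta w_a(q,\eta)\big[(B_S(q+\eta)-B_S(q))\cdot\dip(\eta)\big]\,\dip(\eta).
\]
We have $\Sigma_SB_S=P_S$ whenever $\Sigma_S\ge c_1\mathrm{Id}$. Also $\chi_{aa}\le C\lambda^2\ell_j^{-4}$ by Lemma \ref{lem:sens}. Proposition \ref{prop:cond} therefore gives
\[
|P_S'|\le C|P_S|,\qquad\E|P'_S|^2\le C\lambda^4\ell_j^{-c}|P_S|^2.
\]
Let $P'_j$ be the field equal to $P'_S$ on each $S$. For a constant vector $V$, the function $\nabla^*(V\mathbf 1_S)$ is neutral and has dipole moment $|S|V$. Hence
\begin{equation}\label{eq:decomp}
\Theta_j=\nabla^*P+\nabla^*P'_j+\alpha_j,\qquad\lambda\,\E\|P_j'\|^2=o(1)\|P\|^2,
\end{equation}
where $\alpha_j$ satisfies the assumptions on $\alpha$ in Lemma \ref{lem:electro}(2), with $s=s_j$.

\subsubsection*{2. One block}
Consider $\E(\sum_{a\in\mathcal C}Z_a)^2$ for a class $\mathcal C$ of size $r$. The pairs with $\rho_{ab}<10r$ contribute at most $C\|P\|^2$, because $|Z_a|\le Cr|P_a|$. For the other pairs we use Lemma \ref{lem:bochner} with $\lambda_{ab}=1$, Lemma \ref{lem:electro}(1), \eqref{eq:sumeps} and \eqref{eq:sumchi}. They contribute at most $(C+o(1))\|P\|^2$. The triangle inequality over the classes of a block gives, for $n_1$ large,
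\begin{equation}\label{eq:oneblock}
\E Y_j^2\le C\|P\|^2,\qquad\EE(\Theta_j)\le C\lambda\|P\|^2 .
\end{equation}

\subsubsection*{3. Two blocks}
Let $i<j$. A class in $\mathcal A_i$ has size $r\le\ell_i$, and a class in $\mathcal A_j$ has size $r'\ge s_i^5$. So $\lambda$ times the bound \eqref{eq:sumeps} is $o(1)\|P\|^2$, and Lemma \ref{lem:bochner} gives
\[
\E[Y_iY_j]=\beta\,\E\,\EE(\Theta_i,\Theta_j)+o(1)\|P\|^2 .
\]
By \eqref{eq:decomp},
\[
\EE(\Theta_i,\Theta_j)=\EE(\nabla^*P)+\EE(\nabla^*P,\nabla^*P'_j)+\EE(\nabla^*P'_i,\Theta_j)+\EE(\nabla^*P,\alpha_j)+\EE(\alpha_i,\Theta_j).
\]
The first term is at most $2\pi\|P\|^2$. The next two are $o(1)\|P\|^2$ in expectation, by Cauchy--Schwarz, \eqref{eq:thomson}, \eqref{eq:decomp} and \eqref{eq:oneblock}. The last two are $o(1)\|P\|^2$ by Lemma \ref{lem:electro}(2). For the fourth term we apply it with $r=R$ and $\gamma_Q=\nabla^*(P\mathbf 1_Q)$. For the fifth we apply it to each class of $\mathcal A_j$. Together with \eqref{eq:oneblock}, this proves
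\begin{equation}\label{eq:fisher}
\E Y^2\le\big(2\pi\beta+C/k+o(1)\big)\|P\|^2 .
\end{equation}

\subsubsection*{4. The Cram\'er--Rao inequality}
We may assume $\|\nabla^2f\|<\infty$. Each piece of $\alpha_j$ annihilates affine functions, so $|\langle\alpha_j,f\rangle|\le C_R\|P\|\|\nabla^2f\|$. By \eqref{eq:ibp} and \eqref{eq:decomp},
\begin{equation}\label{eq:cov}
-\E\big[Y\langle q,f\rangle\big]\ge\langle P,\nabla f\rangle-o(1)\|P\|\,\|\mathbf 1_{\Lambda_R}\nabla f\|-C_R\|P\|\|\nabla^2f\| .
\end{equation}
On each $R$-square in $\Lambda_R$, choose $P$ to be the average of $\nabla f/(2\pi\beta)$. Then $\langle P,\nabla f\rangle=2\pi\beta\|P\|^2$, and Poincar\'e's inequality gives
\[
\|\mathbf 1_{\Lambda_R}\nabla f\|^2\le(2\pi\beta)^2\|P\|^2+C_R\|\nabla^2f\|^2 .
\]
Since $\E Y=0$, we have $\Var\langle q,f\rangle\ge-2\E[Y\langle q,f\rangle]-\E Y^2$. Insert \eqref{eq:fisher} and \eqref{eq:cov}, and choose first $k$ and then $n_1$ large in terms of $\delta$. We obtain
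\[
\Var\langle q,f\rangle\ge(1-\delta)2\pi\beta\|P\|^2-C_{R,\delta}\|\nabla^2f\|^2\ge\frac{1-\delta}{2\pi\beta}\|\mathbf 1_{\Lambda_R}\nabla f\|^2-C'_{R,\delta}\|\nabla^2f\|^2 .
\]
Every site at distance at least $2R$ from $\Lambda^c$ lies in $\Lambda_R$, so the theorem follows. \qed

\subsection{Proof of Theorem \ref{theo:clt}}
Let $f=\varphi(\cdot/L)$ and $\eta=-\Delta f/(2\pi\beta)$. Then $\beta\langle\eta,u\rangle=\langle q,f\rangle$, and
\[
\beta\EE(\eta)=\frac{\|\nabla f\|^2}{2\pi\beta}\longrightarrow\frac1{2\pi\beta}\int|\nabla\varphi|^2,\qquad\|\nabla^2f\|\to0 .
\]
By Lemma \ref{lem:laplace} it suffices to show that $\psi(t)\to0$. Theorem \ref{theo:screen} applies to each background $t\eta$, and it gives $\liminf_L\inf_t\psi''(t)\ge0$.

For the opposite bound we use the classical sine-Gordon representation. Let $\phi$ be a Gaussian field with $\mathbf E\,e^{i\langle\eta',\phi\rangle}=e^{-\beta\EE(\eta')/2}$ for all neutral $\eta'$ supported in $\Lambda$. Replace $v_x(k)$ by $v_x(k)+\eps k^2$, which preserves positive definiteness. Then $F_x(\vartheta):=\sum_ke^{-v_x(k)+ik\vartheta}$ is nonnegative, and
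\[
\mathrm K(t\eta)=\mathbf E\Big[e^{-it\langle\eta,\phi\rangle}\int_0^{2\pi}\prod_xF_x(\phi_x+\vartheta)\frac{d\vartheta}{2\pi}\Big]\le\mathrm K(0).
\]
Letting $\eps\to0$ shows that $\psi\le0=\psi(0)$. Hence $\psi'(0)=0$, and Taylor's formula gives $\psi(t)\to0$. \qed

\section{Law of large numbers: upper bound}\label{sec:UB}

In this section and the next, \eqref{eq:Lip} holds and $\Lambda\supset\Dd_{2L}$. The symbol $o(1)$ refers to $L\to\infty$, uniformly over such gases.

\begin{proposition}[Screening of arbitrary test charges]\label{prop:expo}
Uniformly over neutral $\eta$ supported in $\Dd_L$,
\[
\log\E\,e^{\beta\langle\eta,u\rangle}=\frac\beta2\EE(\eta)+o(1)\,\|\eta\|_1\log L .
\]
\end{proposition}
\begin{proof}
First let $\eta=\delta_x-\delta_y$ with $x,y\in\Dd_L$, and put $f=g*\eta$. By \eqref{eq:g}, both $\|\nabla^2f\|^2$ and $\sum_{z\notin\Dd_{3L/2}}|\nabla f(z)|^2$ are bounded. Theorem \ref{theo:screen}, \eqref{eq:thomson} and Lemma \ref{lem:laplace} therefore give $\psi''(t)\ge-o(1)\log L$, uniformly in $t$.

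The change of variables $q\mapsto q\pm\eta$ and \eqref{eq:Lip} give $|\psi(\pm1)|\le K$. Taylor's formula yields $\pm\psi'(0)\le K+o(1)\log L$, that is,
\[
|\E[u(x)-u(y)]|\le o(1)\log L .
\]
This holds uniformly in the background.

A general neutral $\eta$ is a positive combination of such dipoles, with total weight $\|\eta\|_1/2$. So $|\psi'(t)|\le o(1)\|\eta\|_1\log L$ for all $t$, and we integrate over $t\in[0,1]$.
\end{proof}

Fix $a,t>0$. Let $\eta$ be neutral and supported in $\Dd_L$, with $\|\eta\|_1\le2$ and $\EE(\eta)\le a\log L+O(1)$. Markov's inequality, applied with the test charges $\pm(t/a)\eta$, gives
\begin{equation}\label{eq:tail}
\P\big[|\langle\eta,u\rangle|\ge t\log L\big]\le L^{-\beta t^2/(2a)+o(1)} .
\end{equation}
Let $\sigma_B$ denote the uniform probability on a set $B$, and put $\sigma:=\sigma_{\Dd_L}$. Then $\Pot(x)=\langle\delta_x-\sigma,u\rangle$. By \eqref{eq:g}, for $x,y\in\Dd_L$,
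\begin{equation}\label{eq:logcov}
\EE(\delta_x-\sigma,\delta_y-\sigma)=\log\frac L{1+|x-y|}+O(1).
\end{equation}
Put $t_*:=2/\sqrt\beta$. By \eqref{eq:tail} with $a=1$ and a union bound, for every fixed $t>t_*$,
\begin{equation}\label{eq:UB}
\P\Big[\max_{\Dd_L}|\Pot|\ge t\log L\Big]\le L^{2-\beta t^2/2+o(1)}\longrightarrow0 .
\end{equation}
This is the upper bound in Theorem \ref{theo:max}.

\section{Law of large numbers: lower bound}\label{sec:LB}

\subsection{High points are not too unlikely}
\begin{lemma}\label{lem:rooted}
For $\eps>0$ and $L\ge L_0(\beta,K,\eps)$, we have $\P[\max_{\Dd_L}\Pot\ge(t_*-\eps)\log L]\ge L^{-\eps}$.
\end{lemma}
\begin{proof}
Let $\mathcal Z:=\sum_{x\in\Dd_L}e^{\beta t_*\Pot(x)}$. Since $\beta t_*^2=4$, Proposition \ref{prop:expo} gives $\E\mathcal Z=L^{4+o(1)}$. Let $\P_x$ be the law $\P$ tilted by $e^{\beta t_*\Pot(x)}$. It is the gas with background $\mm+t_*(\delta_x-\sigma)$, so Section \ref{sec:UB} applies to it. By \eqref{eq:logcov}, its centered potential $X$ satisfies
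\[
\Pot(y)=X(y)+t_*\log\frac L{1+|x-y|}+O(1).
\]
For dyadic $r\le4L$ let $B_r:=\Dd_L\cap(x+\Dd_r)$. Then
\[
\mathcal Z\le C\sum_r(L/r)^4\,e^{\beta t_*\langle\sigma_{B_r},X\rangle}\sum_{y\in B_r}e^{\beta t_*\langle\delta_y-\sigma_{B_r},X\rangle}.
\]
We have $\EE(\delta_y-\sigma_{B_r})=\log r+O(1)$ for $y\in B_r$. So the inner sum has $\P_x$-expectation at most $r^4L^{o(1)}$.

By \eqref{eq:tail}, $X(x)$ and all the averages $\langle\sigma_{B_r},X\rangle$ are smaller than any fixed multiple of $\log L$, with $\P_x$-probability $1-o(1)$. Hence the event
\[
\GG:=\Big\{\max_{\Dd_L}\Pot\ge(t_*-\eps)\log L,\quad\mathcal Z\le L^{4+\eps/2}\Big\}
\]
has $\P_x(\GG)\ge1/2$ for all $x$, once $L$ is large. Therefore
\[
\tfrac12\E\mathcal Z\le\sum_x\E\big[e^{\beta t_*\Pot(x)}\big]\,\P_x(\GG)=\E[\mathcal Z;\GG]\le L^{4+\eps/2}\,\P(\GG).\qedhere
\]
\end{proof}

\subsection{Resampling distant boxes}
Fix $\eps\in(0,1)$. Put $\ell:=\lfloor L^{1-\eps}\rfloor$ and $m:=\lfloor L^{\eps/4}\rfloor$. Choose $z_1,\dots,z_m\in\Dd_{L/2}$ at mutual distances at least $\rho:=L^{1-\eps/4}/2$. Let
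\[
D_i:=z_i+\Dd_{2\ell},\qquad D_i':=z_i+\Dd_\ell,\qquad W_i(q):=\max_{D_i'}u-\langle\sigma_{D'_i},u\rangle .
\]
Sample $q^0$ from $\P$. Obtain $q^i$ from $q^{i-1}$ by resampling the charges in $D_i$ conditionally on those outside. Every $q^i$ has law $\P$.

\subsubsection*{1. One box succeeds}
The conditional law in $D_i$ is again a gas satisfying \eqref{eq:Lip}, with the same potential $u$, since the outside charges can be put into the background. By Lemma \ref{lem:rooted}, the event $W_i(q^i)\ge(t_*-\eps)\log\ell$ has probability at least $L^{-\eps/8}$, conditionally on $q^0,\dots,q^{i-1}$. With probability $1-o(1)$ it therefore occurs for some $i$.

\subsubsection*{2. Later steps do not spoil it}
By \eqref{eq:UB} with a large $t$, with probability $1-o(1)$ all the $q^j$ satisfy $\max_{\Dd_L}|\Pot|\le C\log L$. Assume this, and let $j\ne i$ and $x,x'\in D_i'$. Put $\eta:=q^j-q^{j-1}$ and $h:=g(x-\cdot)-g(x'-\cdot)$.

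Take a cutoff $\vartheta$ equal to $1$ on $D_j$ and supported in $z_j+\Dd_{3\ell}$, with $|\nabla^k\vartheta|\le C\ell^{-k}$ for $k\le2$. By \eqref{eq:g}, $\|\Delta(\vartheta h)\|_1\le C\ell/\rho$. The function $U:=\Pot(q^j)-\Pot(q^{j-1})$ satisfies $-\Delta U=2\pi\eta$. Hence
\[
|U(x)-U(x')|=|\langle\eta,\vartheta h\rangle|=\tfrac1{2\pi}|\langle U,\Delta(\vartheta h)\rangle|\le C(\ell/\rho)\log L .
\]
Summing over $j>i$ gives $|W_i(q^m)-W_i(q^i)|\le CL^{-\eps/2}\log L$.

\subsubsection*{3. Conclusion}
We have $\EE(\sigma_{D_i'}-\sigma)=\eps\log L+O(1)$. By \eqref{eq:tail} and a union bound, $q^m$ satisfies $|\langle\sigma_{D_i'}-\sigma,u\rangle|\le\eps\beta^{-1/2}\log L$ for all $i$, with probability at least $1-L^{-\eps/4+o(1)}$. Thus, with probability $1-o(1)$,
\[
\max_{\Dd_L}\Pot(q^m)\ge(t_*-\eps)\log\ell-\eps\beta^{-1/2}\log L-1 .
\]
Since $q^m$ has law $\P$ and $\eps$ is arbitrary, Theorem \ref{theo:max} is proved. \qed

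\appendix
\section{Auxiliary proofs}

\subsection{The interaction between two moves}
Let $a$ and $b$ be cells. Sample $q$ from $\P$. Given $q$, sample independent moves $\eta=\tau_a(\delta_\xi-\delta_x)$ and $\eta'=\tau_b(\delta_\zeta-\delta_y)$ from $w_a(q,\cdot)$ and $w_b(q,\cdot)$. Put
\[
A:=\log\frac{w_b(q+\eta,\eta')}{w_b(q,\eta')},\qquad A':=\log\frac{w_a(q+\eta',\eta)}{w_a(q,\eta)},\qquad J:=\beta\EE(\eta,\eta').
\]
Let $\Gamma:=1$ if $\{\xi,x\}$ meets $\{\zeta,y\}$, and $\Gamma:=\min(1,|A|+|A'|+|J|)$ otherwise.

\begin{lemma}\label{lem:Gamma}
We have $\E\Gamma^2\le C\eps_{ab}^2$.
\end{lemma}
\begin{proof}
By symmetry assume $r_a\le r_b$, and let $z_a$ be the center of $Q_a$. For $y'\in Q_b$ define
\[
\gamma(y'):=\begin{cases}r_ar_b/\rho_{ab}^2&\text{if }\rho_{ab}\ge10r_b,\\ \min(1,10r_a/|y'-z_a|)&\text{otherwise.}\end{cases}
\]
The average of $\gamma^2$ over $Q_b$ is at most $C\eps_{ab}^2$. The set $\mathcal N:=\{\gamma=1\}$ contains $Q_a\cap Q_b$. By \eqref{eq:multi1} and \eqref{eq:multi2}, for $x',x''\in Q_a$ and $y',y''\in Q_b\setminus\mathcal N$,
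\begin{equation}\label{eq:cross}
|\EE(\delta_{x'}-\delta_{x''},\delta_{y'}-\delta_{y''})|\le C\big(\gamma(y')+\gamma(y'')\big).
\end{equation}
Write $M:=M_b^{q,\zeta}$ and $\tilde M:=M_b^{q+\eta,\zeta}$, and set
\[
H:=\gamma(\zeta)+\gamma(y)+\langle M,\gamma\rangle+\langle\tilde M,\gamma\rangle .
\]
We claim that $\Gamma\le CH$. We may assume that $H$ is smaller than a small constant. Then $\zeta,y\notin\mathcal N$, so the two moves involve disjoint sites, and $|J|\le CH$.

By Lemma \ref{lem:move}(2) and \eqref{eq:cross}, replacing $q$ by $q+\eta'$ multiplies all the weights that define $M_a^{q,\xi}$ by a common factor times $e^{O(H)}$. So $|A'|\le CH$.

In the same way, there is a number $F>0$ such that
\[
\tilde M(y')=F\,M(y')\,e^{O(\gamma(\zeta)+\gamma(y'))}\qquad\text{for all }y'\in Q_b\setminus\mathcal N .
\]
Sum this over $y'$, and use $M(\mathcal N)+\tilde M(\mathcal N)\le H$. This gives $F=1+O(H)$. Taking $y'=y$ gives $|A|\le CH$, which proves the claim.

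By \eqref{eq:rev}, both $\zeta$ and $y$ are uniform on $Q_b$, and $(q+\eta,\zeta)$ has the same law as $(q,\zeta)$. By Jensen's inequality, each of the four terms of $H$ has second moment at most the average of $\gamma^2$.
\end{proof}

\subsection{Proof of Lemma \ref{lem:sens}}
Let $a'\in\mathcal A(S)$, and use the notation above for the pair $(a',b)$. The total variation distance between $w_{a'}(q+\eta',\cdot)$ and $w_{a'}(q,\cdot)$ is
\[
\E\big[(1-e^{A'})_+\mid q,\eta'\big]\le\E[\Gamma\mid q,\eta'].
\]
By \eqref{eq:Sigma}, Minkowski's inequality and Lemma \ref{lem:Gamma},
\[
\chi_{ab}\le\frac C{n_js_j^2}\sum_{a'\in\mathcal A(S)}r_{a'}^2\,\eps_{a'b}.
\]
For the cells $a'\in\mathcal A(S)$ of one size $r\le\ell_j$,
\[
\sum_{a'}r^2\eps_{a'b}\le C\lambda\ell_jr_b\sum_{a'}\frac{r^2}{(r+r_b+\rho_{a'b})^2}\le C\lambda^2\frac{\ell_jr_b\,s_j^2}{(s_j+r_b+\rho_{ab})^2}.
\]
Indeed, if $r_b+\rho_{ab}\ge10s_j$, then all the terms of the middle sum are comparable. Otherwise that sum is $O(\log s_j)$. There are at most $n_j$ sizes, and the lemma follows. \qed

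\subsection{Proof of Lemma \ref{lem:bochner}}
We may assume that $P_a$ and $P_b$ are nonzero. The triple $(q,\eta,\eta')$ has weight $\omega:=p(q)w_a(q,\eta)w_b(q,\eta')$. Write
\[
h:=h_a(q,\eta),\quad\tilde h:=h_a(q+\eta',\eta),\quad h':=h_b(q,\eta'),\quad\tilde h':=h_b(q+\eta,\eta').
\]
By definition,
\[
\E[Z_aZ_b]=\E[hh'],\qquad\beta\,\E\,\EE(\theta_a,\theta_b)=\tfrac14\E[Jhh'].
\]

Consider the commuting involutions
\[
\iota_a(q,\eta,\eta'):=(q+\eta,-\eta,\eta'),\qquad\iota_b(q,\eta,\eta'):=(q+\eta',\eta,-\eta').
\]
Suppose that $\{\xi,x\}$ and $\{\zeta,y\}$ are disjoint. By \eqref{eq:rev} and Lemma \ref{lem:move}(2), the identity, $\iota_a$, $\iota_b$ and $\iota_a\iota_b$ send the triple to triples with weights
\[
\omega,\qquad\omega e^A,\qquad\omega e^{A'},\qquad\omega e^{A+A'+J}.
\]
At these four triples the product $hh'$ takes the values $hh'$, $-h\tilde h'$, $-\tilde hh'$ and $\tilde h\tilde h'$.

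Let $\GG$ be the set of triples for which the sites are disjoint and the four weights are within a factor $e$ of one another. This set is invariant under both involutions. Averaging over them gives the Bochner identity
\begin{equation}\label{eq:bochner}
\E[hh';\GG]=\tfrac14\E\Big[(h-e^{A'}\tilde h)(h'-e^A\tilde h')+e^{A+A'}(e^J-1)\tilde h\tilde h'\,;\ \GG\Big].
\end{equation}

Put $V:=|h-\tilde h|/(r_a|P_a|)$ and $V':=|h'-\tilde h'|/(r_b|P_b|)$. On $\GG$ we have $|A|+|A'|+|J|\le4\Gamma$. So the integrand on the right of \eqref{eq:bochner} equals
\[
Jhh'+O\big(r_ar_b|P_a||P_b|\,(\Gamma^2+V^2+V'^2)\big).
\]
Let $S$ be the square with $a\in\mathcal A(S)$, and let $F:=|\Sigma_S(q+\eta')-\Sigma_S(q)|$. Since $\Phi$ is Lipschitz, $V\le C(F+F\circ\iota_a)$. On $\GG$ the map $\iota_a$ changes weights by a factor at most $e$. Hence $\E[V^2;\GG]\le C\chi_{ab}^2$, and likewise $\E[V'^2;\GG]\le C\chi_{ba}^2$.

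Outside $\GG$ we have $\Gamma=1$. Moreover $|J|\le C\lambda_{ab}$ always, by \eqref{eq:multi1} and \eqref{eq:multi2}. So the complement of $\GG$ contributes at most $C\lambda_{ab}r_ar_b|P_a||P_b|\,\E\Gamma^2$ to each of $\E[hh']$ and $\E[Jhh']$. Lemma \ref{lem:Gamma} completes the proof. \qed

\subsection{Proof of Lemma \ref{lem:electro}}
(1) Let $\bar\theta_a:=\nabla^*\big(r^{-2}\dip(\theta_a)\mathbf 1_{Q_a}\big)$. We have $|\dip(\theta_a)|\le Cr^2|P_a|$, so \eqref{eq:thomson} gives
\[
\EE\Big(\sum_{a\in\mathcal C}\bar\theta_a\Big)\le C\|P\|^2,\qquad|\EE(\bar\theta_a,\bar\theta_b)|\le Cr^2|P_a||P_b| .
\]
Removing the pairs with $\rho_{ab}<10r$ proves the first bound for $\bar\theta$ in place of $\theta$.

The function $\theta_a-\bar\theta_a$ is neutral, has no dipole moment, and has $\ell^1$ norm at most $Cr|P_a|$. By \eqref{eq:multi2}, for $\rho_{ab}\ge10r$,
\[
|\EE(\theta_a,\theta_b)-\EE(\bar\theta_a,\bar\theta_b)|\le C|P_a||P_b|\,r^5\rho_{ab}^{-3}.
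\]
By \eqref{eq:schur} these differences sum to at most $C\|P\|^2$. For the second bound, add the pairs with $\rho_{ab}<10r$. By \eqref{eq:multi1}, each contributes at most $C\lambda r^2|P_a||P_b|$.

(2) For an $r$-square $Q'$ let $\alpha_{Q'}:=\sum_{S\subset Q'}\alpha_S$. Let $z_S$ be the center of $S$. By \eqref{eq:multi1}, for every $y$,
\[
|g*\alpha_{Q'}(y)|\le Cs^2|P_{Q'}|\sum_{S\subset Q'}\frac{\lambda s^2}{(s+|y-z_S|)^2}\le C\lambda^2s^2|P_{Q'}| .
\]
Let $\rho$ be the distance between the centers of $Q$ and $Q'$. If $\rho<10r$ we use the last bound. Otherwise we apply \eqref{eq:multi2} to each of the $(r/s)^2$ terms $\alpha_S$. In both cases
\[
|\EE(\alpha_{Q'},\gamma_Q)|\le C\lambda^2s^2r^4\,\frac{|P_Q||P_{Q'}|}{(r+\rho)^3},
\]
and \eqref{eq:schur} gives the result. \qed

\end{document}
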